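# Spectral norms of powers and the γ-rigidity conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Hamiltonian diffeomorphism $\phi$ of a closed symplectically aspherical $2n$-manifold satisfies $\gamma(\phi)\le(4n+1)\gamma(\phi^k)$ for all $k\ge1$. This proves the γ-rigidity conjecture and answers Polterovich's question on recurrence in Hofer's metric, in all dimensions. On strongly semipositive manifolds we prove that every γ-rigid map is a homological pseudo-rotation, and that a nontrivial one exists only if the manifold is uniruled.

## 1. Introduction

Let $(M^{2n},\omega)$ be closed and connected. Write $c(\zeta;H)$ for spectral invariants with rational coefficients, and $c(H)=c([M];H)$. The spectral norm of $\phi\in\mathrm{Ham}(M,\omega)$ is
$$\gamma(\phi)=\inf\{c(H)+c(\bar H):\phi_H=\phi\}.$$
The map $\phi$ is *γ-rigid* if $\liminf_{k\to\infty}\gamma(\phi^k)=0$.

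Çineli and Seyfaddini [CS] proved the strong closing lemma for γ-rigid maps. The only examples they knew were rotations, certain pseudo-rotations, and their products. They recorded the conjecture that symplectically aspherical manifolds carry no γ-rigid map except the identity. The version for Hofer's norm goes back to Polterovich [Po]; see also [GG2].

**Previous results.**

- Çineli, Ginzburg and Gürel [CGG] showed that $C^\infty$-generic maps are not γ-rigid.
- Alizadeh and Shelukhin [AS] proved the conjecture for surfaces, over any field. In higher dimensions they treated autonomous flows on symplectically hyperbolic manifolds, and functions of the moment map on monotone toric manifolds.
- Recurrence along *prime* iterates, for the Hofer and integral spectral norms, was excluded in unpublished work reported in [AS]. Shelukhin [Sh2] excluded actions of the $p$-adic integers.
- Nontrivial maps of *finite order* do not exist in the aspherical case [Po]. They are generalized pseudo-rotations in the monotone case [AtS], and they always force uniruledness [BSWX].

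**New results.**

**Theorem A.** *Suppose that $\omega$ and $c_1$ vanish on $\pi_2(M)$. Then for all $\phi\in\mathrm{Ham}(M,\omega)$ and $k\ge1$,*
$$\gamma(\phi)\le\Big(4n+\frac1k\Big)\gamma(\phi^k).$$

**Corollary 1.** *On such a manifold, the positive iterates of any $\phi\neq\mathrm{id}$ are bounded away from the identity in the spectral, Hofer and $C^0$ metrics. The $C^0$ statement also holds for Hamiltonian homeomorphisms, and for compactly supported Hamiltonian diffeomorphisms of $\mathbb R^{2n}$.*

Call $M$ *strongly semipositive* if no $A\in\pi_2(M)$ has $\omega(A)>0$ and $2-n\le c_1(A)<0$. This class contains all aspherical, monotone, Calabi–Yau and four-dimensional symplectic manifolds. Let $\beta(\phi)$ be Usher's boundary depth [Us], the length of the longest finite bar in the rational Floer barcode of contractible orbits.

**Theorem B.** *If $M$ is strongly semipositive, then $\beta(\phi)\le(4n+5)\gamma(\phi^k)$ for all $\phi$ and all $k\ge2$. Hence a γ-rigid map is a homological pseudo-rotation: none of its iterates has a finite bar.*

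This extends to roots the inequality $\beta\le\gamma$ of Kislev and Shelukhin [KS].

**Theorem C.** *If a strongly semipositive $M$ admits a γ-rigid map $\phi\ne\mathrm{id}$, then $M$ is geometrically uniruled: for every compatible $J$, a nonconstant $J$-sphere passes through every point.*

**Corollary 2.** *Let $M$ be strongly semipositive, and let all iterates of $\phi$ be nondegenerate. If $\phi$ is γ-rigid, it has exactly $\dim H_*(M;\mathbb Q)$ contractible periodic points. On $\mathbb{CP}^n$, such a $\phi$ is γ-rigid if and only if it has exactly $n+1$ periodic points.*

We do not prove a new closing lemma. Theorems B and C show that, in this class of manifolds, the criterion of [CS] can apply only to homological pseudo-rotations of uniruled manifolds and to the identity.

**Idea of the proof.** We use $\mathbb Z/p$-equivariant power operations, as developed in [Se3, SZ, SW]. The point class has a nonzero Steenrod power. Therefore an equivariant family of Floer equations over a highly connected base, with $p$ punctures carrying the point class of $\phi^{-1}$, must have a solution.

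The new step is to take $p\equiv1\pmod k$ and add $O(p)$ further punctures carrying the units of $\phi^{k}$ and $\phi^{-k}$. We move these punctures so that *every* surface in the family has a long neck with monodromy exactly $\phi$. In the aspherical case the action on that neck is bounded independently of $p$. Positivity of energy then gives Theorem A as $p\to\infty$.

## 2. Floer-theoretic input

From now on $M$ is strongly semipositive. We use classical transversality, compactness, gluing and orientation theory [HS, PSS, MS, Se2]. We fix one generic compatible $J$ and perturb only Hamiltonian terms. Semipositivity then excludes bubbling in moduli spaces of dimension at most one, whatever the dimension of the parameter space.

### 2.1 Complexes

Let $\Lambda$ be the ring of series $\sum a_iT^{\lambda_i}$ with real exponents $\lambda_i\to+\infty$. Let $\Lambda_0$ and $\Lambda_+$ consist of the series with nonnegative and positive exponents respectively.

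For a regular Hamiltonian $F$, let $C(F)$ be the free $\Lambda_0$-module on its contractible one-periodic orbits, graded mod 2. The differential counts trajectories with weight $\pm T^{\text{energy}}$. The PSS map identifies $H(C(F)\otimes\Lambda)$ with $QH=H_*(M;\Lambda)$. The number $c(\zeta;F)$ is the least $c$ such that $T^c\zeta$ is represented in $C(F)$.

Over a ground field, $C(F)$ is a direct sum of copies of $\Lambda_0$ and of complexes
$$\langle a,b\rangle,\qquad \partial b=T^{\beta_i}a,\quad \beta_i>0.\tag{1}$$
The $\beta_i$ are the finite bar lengths [UZ].

Let $H$ generate $\phi$. Put $H^{(j)}(t,x)=jH(jt,x)$, which generates $\phi^j$, and take $\bar H=H^{(-1)}$. All the inequalities we prove are continuous in $H$, so we assume that $H$ is regular. Fix $k\ge2$. We use the following complexes:

- $C_1=C(H)$ and its dual $C_{-1}=C(\bar H)$.
- $C_{\pm k}=C(H_{\pm k})$, where $H_{\pm k}\ge H^{(\pm k)}$ are arbitrarily small regular perturbations.
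- $C_0$, the Morse complex over $\Lambda_0$ of a function with a unique minimum $pt$ and a unique maximum $[M]$.

### 2.2 Operations

A *surface* will mean a sphere with finitely many inputs and at most one output, together with a map $f$ to $S^1=\mathbb R/\mathbb Z$. Each input or output has a weight $j\in\{0,\pm1,\pm k\}$. If $j\neq0$, it is a cylindrical end on which $f=jt$. If $j=0$, it is a marked point near which $f$ is constant, with a Morse half-trajectory attached as in [PSS]. Weights $\pm k$ occur only at inputs.

We consider the equation
$$(dw-X_K)^{0,1}=0,\qquad K=H_f\,df,$$
modified on the ends of weight $\pm k$ by a monotone homotopy from $H_{\pm k}$ to $H^{(\pm k)}$. The connection $H_f\,df$ is pulled back from a circle, so it is flat. Hence
$$0\le E(w)\le E^{\rm top}(w):=\sum_{\rm in}\mathcal A-\sum_{\rm out}\mathcal A,\tag{2}$$
where the actions $\mathcal A$ use cappings compatible with $w$. For a closed sphere, $E^{\rm top}$ is the symplectic area. The same estimate holds on subsurfaces. After a small perturbation of $K$ it holds up to an arbitrarily small error.

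We use three standard facts.

**(F1)** Consider a family of surfaces over a compact oriented manifold with corners $P$, possibly breaking along boundary faces. After a small perturbation, relative to faces already treated, the count of rigid solutions with weights $\pm T^{E^{\rm top}}$ defines an operation $\Phi_P$ with $[\partial,\Phi_P]=\Phi_{\partial P}$. Broken faces contribute compositions.

One allowed breaking is *pinching* a circle on which $f$ has degree zero. We make $f$ constant near the circle, collapse the circle to a node, and insert a Morse trajectory whose length tends to infinity.

**(F2)** Over $\Lambda$, a single surface with an output induces the quantum product of its inputs [PSS].

**(F3)** Let $W$ be a nonnegatively graded complex of free modules over the group ring of $\mathbb Z/p$. If $\mu$ and $\mu'$ are homotopic chain maps, then $1_W\otimes\mu^{\otimes p}$ and $1_W\otimes\mu'^{\otimes p}$ are equivariantly homotopic [Ma, Lemma 1.1].

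The group $\mathbb Z/p$ will always permute the cells of our parameter spaces freely. We choose perturbations on one cell in each orbit and transport them, so no equivariant transversality problem arises. Unspecified signs are Koszul signs.

### 2.3 Choice of cycles and of the prime

Fix $\epsilon>\gamma(\phi^k)$. Changing the Hamiltonian that generates $\phi^k$ replaces $[M]$ by a Seidel element in the spectral invariant [Se1, MS]. Seidel elements are even and invertible. So there are an even invertible $S\in QH$, a number $\delta>0$, and cycles
$$u\in T^\delta C_k,\qquad v\in T^\delta C_{-k},\qquad [u]=S,\qquad [v]=T^\epsilon S^{-1}.\tag{3}$$
Choose also a cycle $e\in T^{-c(H)}C_1$ representing $[M]$, and a cycle $y\in C_{-1}$ representing $T^{c(pt;\bar H)}pt$.

The complexes, PSS maps and Seidel elements are defined over $\mathbb Z$. The decomposition (1) is obtained by finitely many elimination steps, each inverting one leading coefficient. Minimal representatives are then obtained by discarding boundary components. Thus all these choices can be made over $\mathbb Z[1/D]$ for some $D$.

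By Dirichlet's theorem there are arbitrarily large odd primes
$$p=kh+1,\qquad p\nmid D.$$
**From now on we reduce all these data modulo such a prime.** The bar lengths and the action bounds on our cycles are the rational ones, and do not depend on $p$.

We take perturbations so small that the total error in (2) is less than $\delta$. Every operation or homotopy into which $u$ or $v$ has been inserted is then defined over $\Lambda_0$.

**Lemma 3.** *Suppose a surface has $r\ge1$ inputs of weight $k$ and $r$ inputs of weight $-k$, filled with $u$ and $v$.*

1. *If what remains is one input and one output of weight 1, the operation is homotopic over $\Lambda_0$ to $T^{r\epsilon}\mathrm{id}$.*
2. *If what remains is inputs of weights $1,-1$ and an output of weight 0, the operation is homotopic over $\Lambda_0$ to $T^{r\epsilon}\pi$. Here $\pi:C_1\otimes C_{-1}\to C_0$ is a chain map over $\Lambda_0$ whose $pt$-coefficient is the duality pairing.*

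*Proof.* Pinch a circle enclosing the $2r$ inputs. By (F2), the enclosed disc produces the class $T^{r\epsilon}[M]$ in $QH$. The same holds in $H(C_0)$, because that module is torsion free. The constraint $[M]$ is vacuous.

The remaining surface is a cylinder on which $f$ has degree one. Deform $f$ to $t+\theta(s)$, take this as the new angular coordinate, and deform the conformal structure to the standard one. The connection stays flat, and the equation becomes Floer's equation for $H$. This gives (1).

In case (2), the resulting map $\pi$ counts Floer cylinders with an output marked point. Its $pt$-coefficient counts cylinders of index zero, and these are stationary. ∎

## 3. A highly connected family of surfaces

Set
$$G=\mathbb Z/p,\qquad N=2n(p-1),\qquad m=2n+3,$$
and fix an integer $L$ with $N\le L\le(2n+2)p$.

Divide $S^1$ into $p$ equal arcs, permuted by $G$. Inside each arc choose, equivariantly, $2m+2$ distinct *sites*: one of weight $1$, one of weight $-1$, $m$ of weight $k$, and $m$ of weight $-k$. Let $U$ and $V$ be the sets of all sites of weight $k$ and $-k$. Define a poset, ordered by inclusion:
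$$Q=\{q\subset U\cup V:\ |q\cap U|-|q\cap V|=h,\ \ |q\cap V|\le L\},\qquad \operatorname{rk}q=|q\cap V|.$$
Let $X_r$ be the order complex of the elements of rank at most $r$, and let $X=X_L$.

**Lemma 4.** *$G$ acts freely on $X$. For $0\le r\le L$, the complex $X_r$ is $r$-dimensional and $(r-1)$-connected.*

*Proof.* A $G$-invariant $q$ would give $p\mid h$, but $0<h<p$. Since $G$ preserves rank, it acts freely on chains too.

The poset in question is a Segre product in the sense of [BW]; we give the shelling. Consider the subsets of $U$ with sizes in $[h,h+r]$, and the subsets of $V$ with sizes in $[0,r]$. Note that $h+r\le mp=|U|$. Both posets are rank selections of Boolean lattices, so their order complexes are pure of dimension $r$ and shellable [Bj].

For a facet $F$ and $I\subset\{0,\dots,r\}$, write $F_I$ for its face with ranks in $I$. Shellability means that there are sets $I(F)$ such that $F_I$ lies in no earlier facet exactly when $I\supset I(F)$.

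Facets of $X_r$ are pairs $(F,F')$ of facets. Order them lexicographically. The face $(F_I,F'_I)$ lies in no earlier facet exactly when $I\supset I(F)\cup I(F')$. So $X_r$ is pure and shellable, hence $(r-1)$-connected. ∎

Consequently $H^d(BG;\mathbb F_p)\to H^d(X/G;\mathbb F_p)$ is bijective for $d<L$ and injective for $d=L$. If $z\in H^2(BG;\mathbb F_p)$ is the standard generator, then
$$z^{N/2}\neq0\quad\text{in }H^N(X/G;\mathbb F_p).\tag{4}$$

**The surfaces.** Let $\sigma=(q_0\supsetneq\dots\supsetneq q_d)$ be a simplex of $X$, and let $\rho\in[0,\infty)^{d+1}$. Divide the sites into $d+2$ blocks:

- block $0$ consists of the sites of weight $1$ and of $(U\cup V)\setminus q_0$;
- block $i$ is $q_{i-1}\setminus q_i$, for $1\le i\le d$;
- block $d+1$ consists of $q_d$ and the sites of weight $-1$.

For a site $t_j$ in block $i$, puncture $\mathbb R\times S^1$ at $(s_j,t_j)$, where $s_j=\rho_0+\dots+\rho_{i-1}$.

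Fix a map $\vartheta:(\mathbb R\times S^1)\setminus\{(0,0)\}\to S^1$ with the following properties. It vanishes for $s\le-1$ and outside a very thin strip around $t=0$. It is independent of $s$ and of degree one for $s\ge1$. Near the puncture it is the angular coordinate. Put
$$f^0(s,t)=\sum_j\operatorname{wt}(t_j)\,\vartheta(s-s_j,t-t_j).$$
The strips are disjoint, so each puncture is an input of the prescribed weight.

Call the region between blocks $i$ and $i+1$ the *neck* $q_i$. To its right lie exactly the $p$ sites of weight $-1$ and the sites in $q_i$. The total weight is zero, so the degree of $f^0$ on this neck is
$$p-k|q_i\cap U|+k|q_i\cap V|=p-kh=1.\tag{5}$$

At distance at least 1 from the blocks, we therefore have $f^0=t+\theta_{q_i}+g_{q_i}(t)$, with $g_{q_i}$ real-valued of mean zero. Subtract $g_{q_i}$ times a cutoff in $s$. We take the cutoff to be zero when $\rho_i\le3$. When $\rho_i\ge5$, it equals 1 at distance at least 2 from the blocks and has a fixed profile at both ends. In the same way, make the map constant beyond the last block. Call the result $f$.

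Fill in the points $s=\pm\infty$, and regard $s=-\infty$ as an input of weight 0. This gives surfaces $\Sigma(\sigma,\rho)$ with three properties:

- At $\rho_i=0$ we recover the surface for the face $\partial_i\sigma$ that omits $q_i$.
- On a long neck, the equation is Floer's equation for $H$ in the angular coordinate $f$.
- For $g\in G$, rotation identifies $\Sigma(\sigma,\rho)$ with $\Sigma(g\sigma,\rho)$, preserving $f$.

For each $R>0$, the parameters with $\sum\rho_i=R$ form a copy of $X$. Let $W=C_*(X;\Lambda_0)$. Inserting $u$ at all sites of $U$ and $v$ at all sites of $V$, we obtain a $G$-invariant chain map
$$\Phi^R:W\otimes C_0\otimes(C_1\otimes C_{-1})^{\otimes p}\to\Lambda_0.$$

## 4. The count is a Steenrod power

Consider the constant family over $X$ of closed spheres with $K=0$, with a marked input at $-\infty$ and $p$ marked inputs permuted by rotation. A small equivariant perturbation gives
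$$\Psi:W\otimes C_0\otimes C_0^{\otimes p}\to\Lambda_0.$$
There are no negative exponents. Indeed, a solution of nonpositive area has tiny energy and is therefore null-homotopic.

**Lemma 5.** *$\Phi^R$ is equivariantly homotopic over $\Lambda_0$ to $\Psi\circ(1\otimes1\otimes\mu^{\otimes p})$, where $\mu:C_1\otimes C_{-1}\to C_0$ is an operation as in Lemma 3(2) with $r=m$.*

*Proof.* Let $R$ decrease to 0, keeping $X$ as the parameter space. All the surfaces become a single $G$-symmetric surface. Choose $p$ disjoint discs, permuted by $G$, each containing the punctures of one arc.

Each disc has total weight zero, so $f$ lifts to a real function on the complement of the discs. This lift is $G$-invariant, because $G$ fixes $-\infty$. Deform it equivariantly to a constant, and pinch all $p$ boundary circles simultaneously. Now apply (F1). ∎

For cycles $\zeta,\alpha\in C_0$ with $\alpha$ even, let $\psi(\zeta,\alpha)\in H^*(X/G;\Lambda_0)$ be the class of $\Psi(\,\cdot\otimes\zeta\otimes\alpha^{\otimes p})$. By (F3) it depends only on $[\zeta]$ and $[\alpha]$.

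**Lemma 6.** *If the $pt$-coefficient of $\alpha$ is $1$ modulo $\Lambda_+$, then*
$$\psi([M],\alpha)\equiv\pm z^{N/2}+(\text{terms of degree}<N)\pmod{\Lambda_+}.$$

*Proof.* Modulo $\Lambda_+$ only null-homotopic spheres count. Over a $d$-simplex, with constraints of codimensions $\kappa_1,\dots,\kappa_p$, their moduli space has dimension $d+2n-\sum\kappa_j$. So there is no contribution for $d>N$, and only $pt^{\otimes p}$ contributes for $d=N$.

The class in degree $N$ is unchanged by equivariant deformations of the perturbation and of the point constraints. Set $K=0$, so that the solutions are constant maps, which are regular. Move the constraints to the components of a generic equivariant map $X\to(\mathbb C^n)^p$, where $\mathbb C^n$ is a chart of $M$.

We are now counting the parameters at which all $p$ points coincide. This is the Euler class of the representation $(\mathbb C^p/\mathbb C)^{\oplus n}$, namely
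$$\big((p-1)!\,z^{p-1}\big)^n=(-1)^nz^{N/2}.\qquad∎$$

## 5. Proof of Theorem A and Corollary 1

The case $k=1$ is trivial, so let $k\ge2$. In the aspherical case, actions of contractible loops do not depend on cappings. By [Sc],
$$\gamma(\phi^j)=c(H^{(j)})+c(H^{(-j)}),\qquad c(pt;\bar H)=-c(H).$$

Identify an orbit $x$ of the ordinary Floer complex with $T^{-\mathcal A(x)}x$. Up to powers of $T$, take $u,v$ to be action-minimizing ordinary cycles representing $[M]$, and $y$ one representing $pt$. The orbits occurring in $u$, $v$ and $y$ then have actions at most $c(H_k)$, $c(H_{-k})$ and $-c(H)$ respectively.

Take $L=N$. By (F2), $\mu(e\otimes y)$ represents a nonzero multiple of $pt$. Lemmas 5 and 6 and equation (4) show that
$$\Phi^R\big(\,\cdot\otimes[M]\otimes(e\otimes y)^{\otimes p}\big)\neq0 .$$
Hence, for every $R$ and arbitrarily small perturbations, there is a solution $w$ on some $\Sigma(\sigma,\rho)$ with $\sum\rho_i=R$. It is asymptotic to orbits occurring in $e,y,u,v$.

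By (2), the energy of $w$ is bounded independently of $R$. Some neck $q$ has length at least $R/(N+1)$. For large $R$ this neck therefore contains a circle whose image $x$ satisfies $\|\dot x-X_H(x)\|_{L^2}\le1$.

The loop $x$ is contractible, since all the asymptotic orbits are. Its length is at most $1+\max|X_H|$. Contractible loops of bounded length have bounded action, by Arzelà–Ascoli and asphericity. Thus $\mathcal A_H(x)\le A_H$, for a constant $A_H$ **independent of $p$**.

Apply (2) to the part of the surface to the right of this circle. Its inputs are $x$, together with $p$ orbits from $y$, $h+\operatorname{rk}q$ orbits from $u$, and $\operatorname{rk}q$ orbits from $v$. We have $\operatorname{rk}q\le N$ and $c(H_k)+c(H_{-k})\ge0$. Therefore
$$0\le A_H+1-p\,c(H)+h\,c(H_k)+N\big(c(H_k)+c(H_{-k})\big).$$

Divide by $p$ and let $p\to\infty$. Then let $H_{\pm k}\to H^{(\pm k)}$. We obtain
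$$c(H)\le\frac1k\,c(H^{(k)})+2n\,\gamma(\phi^k).$$
Adding the same inequality for $\bar H$ proves Theorem A. ∎

*Proof of Corollary 1.* The norm $\gamma$ is nondegenerate and is bounded above by Hofer's norm. This gives the first two statements.

By [BHS], $\gamma$ is $C^0$-continuous and extends continuously to Hamiltonian homeomorphisms. Theorem A passes to this extension. The extension is nondegenerate by the energy–capacity inequality, because a nontrivial homeomorphism displaces a closed ball. This gives the $C^0$ statements on $M$. For $\mathbb R^{2n}$, embed a ball containing the support of a generating Hamiltonian into a large torus. ∎

## 6. Proof of Theorem B and Corollary 2

When $M$ has spheres, the action on a neck is unbounded. We replace the action bound by a count of bar lengths, in the spirit of [Sh1].

### 6.1 Factoring through the necks

Allow $\rho_i=\infty$, so that the surface breaks along the neck $q_i$. By (5), the complex at such a break is $C_1$. For $\sigma=(q_0,\dots,q_d)$ we obtain three operations.

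- The part to the left of $q_d$, with parameters $\rho_0,\dots,\rho_{d-1}$, gives $\Pi_\sigma:C_0\otimes C_1^{\otimes p}\to C_1$.
- For $d\ge1$, the part between $q_0$ and $q_d$, with parameters $\rho_1,\dots,\rho_{d-1}$, gives $F_\sigma:C_1\to C_1$.
- The part to the right of $q_0$, with parameters $\rho_1,\dots,\rho_d$, gives $\Theta_\sigma:C_1\to(C_{-1}^{\otimes p})^\vee$.

Each piece contains a site of $U\cup V$, so all three are defined over $\Lambda_0$. Write $\sigma_{\le i}=(q_0,\dots,q_i)$ and $\sigma_{\ge i}=(q_i,\dots,q_d)$. The faces $\rho_i=0$ and $\rho_i=\infty$ give
$$\begin{aligned}
[\partial,\Pi_\sigma]&=\textstyle\sum_{0\le i<d}\pm\big(\Pi_{\partial_i\sigma}-F_{\sigma_{\ge i}}\Pi_{\sigma_{\le i}}\big),\\
[\partial,F_\sigma]&=\textstyle\sum_{0<i<d}\pm\big(F_{\partial_i\sigma}-F_{\sigma_{\ge i}}F_{\sigma_{\le i}}\big),\\
[\partial,\Theta_\sigma]&=\textstyle\sum_{0<i\le d}\pm\big(\Theta_{\partial_i\sigma}-\Theta_{\sigma_{\ge i}}F_{\sigma_{\le i}}\big).
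\end{aligned}$$

These are the relations of a homotopy coherent diagram. Its homotopy colimit is $\tilde{\mathcal C}=W\otimes C_1$, with differential
$$\sigma\otimes x\mapsto\pm\sigma\otimes\partial x+\sum_{i\ge1}\pm\big(\partial_i\sigma\otimes x-\sigma_{\ge i}\otimes F_{\sigma_{\le i}}x\big).$$
The same relations show that
$$\Pi(\sigma\otimes\mathbf x)=\sum_i\pm\,\sigma_{\ge i}\otimes\Pi_{\sigma_{\le i}}\mathbf x,\qquad \Theta(\sigma\otimes x)=\pm\Theta_\sigma x$$
define equivariant chain maps
$$W\otimes C_0\otimes C_1^{\otimes p}\xrightarrow{\ \Pi\ }\tilde{\mathcal C}\xrightarrow{\ \Theta\ }(C_{-1}^{\otimes p})^\vee .$$

Consider the parameter region $\{\rho\in[0,\infty]^{d+1}:\sum\rho_i\ge1\}$. Its boundary consists of the simplex $\sum\rho_i=1$, the corresponding regions for the $\partial_i\sigma$, and the faces $\rho_i=\infty$. The last faces contribute $\Theta_{\sigma_{\ge i}}\Pi_{\sigma_{\le i}}$. So (F1) gives an equivariant homotopy over $\Lambda_0$:
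$$\Theta\circ\Pi\simeq\Phi^1.\tag{6}$$

### 6.2 An upper bound for the torsion

Let $\mathcal C$ be the complex of coinvariants of $\tilde{\mathcal C}$, filtered by $\dim\sigma\in[0,L]$. Let $E^j_d$ be the resulting spectral sequence. Put $\mathbb H=H(C_1)$ and $b_d=\dim H_d(X/G;\mathbb F_p)$. Thus $b_d=1$ for $0\le d<L$.

**Lemma 7.**

1. *$E^2_d$ is the direct sum of $\mathbb H^{b_d}$ and a module killed by $T^\epsilon$.*
2. *For $j\ge2$, the differential on $E^j$ has torsion image. Hence $\operatorname{Tors}E^j_d$ is a subquotient of $\operatorname{Tors}E^2_d$.*

*Proof.* (1) By Lemma 3(1), $E^1=\mathcal R\otimes\mathbb H$, where $\mathcal R$ is $C_*(X/G;\Lambda_0)$ with differential
$$\sigma\mapsto T^{\epsilon(\operatorname{rk}q_0-\operatorname{rk}q_1)}\partial_0\sigma+\sum_{i\ge1}(-1)^i\partial_i\sigma .$$
This is the Rees complex of the filtration by the subspaces $X_r/G$. It is therefore a sum of $b_d$ copies of $\Lambda_0$ in each degree $d$, of acyclic summands, and of complexes
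$$\Lambda_0\xrightarrow{T^{\epsilon(r'-r)}}\Lambda_0,$$
one for each class that is born at level $r$ and dies at level $r'>r$.

By Lemma 4, $H_*(X_r,X_{r-1})$ vanishes below degree $r$. The action is free, so the same holds after dividing by $G$. The homology also vanishes above degree $r$, by dimension. A class born at level $r$ thus has degree $r$, and can only die at level $r+1$. This proves (1).

(2) Insert $e^{\otimes p}$ into $\Pi$. This gives a filtered chain map
$$\Pi^e:C_*(X/G)\otimes C_0\otimes\Lambda\to\mathcal C\otimes\Lambda .$$
By (F2) and (3), its effect on $E^1$ is
$$\sigma\otimes\zeta\mapsto\sigma\otimes T^{\epsilon(mp-\operatorname{rk}q_0)}S^{-h}\zeta .\tag{7}$$
This is an isomorphism. The spectral sequence of the source degenerates at $E^2$. Hence so does that of $\mathcal C\otimes\Lambda$, which proves (2). ∎

All the modules here are finitely presented over the valuation ring $\Lambda_0$. For a torsion module $Y=\bigoplus\Lambda_0/T^{a_i}$, let
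$$\ell_\lambda(Y)=\sum\max(a_i-\lambda,0)$$
be the length of $T^\lambda Y$. Length is additive in exact sequences, so $\ell_\lambda$ does not increase on passing to subquotients. For $Y'\subset Y$ we also have
$$\ell_{\lambda+\lambda'}(Y)\le\ell_\lambda(Y')+\ell_{\lambda'}(Y/Y').$$
Indeed, put $Y_1=Y'\cap T^{\lambda'}Y$. Then $T^\lambda Y_1\subset T^\lambda Y'$, and $T^{\lambda+\lambda'}Y/T^\lambda Y_1$ is a quotient of $T^{\lambda'}(Y/Y')$.

Let $\tau$ be the total finite bar length of $C_1$, which is independent of $p$. By Lemma 7, $\operatorname{Tors}H(\mathcal C)$ has a filtration with $L+1$ graded pieces. The first $L$ have $\ell_\epsilon\le\tau$, and the last is killed by $T^{\epsilon+\tau}$. Therefore
$$\ell_\lambda\big(\operatorname{Tors}H(\mathcal C)\big)\le L\tau,\qquad\text{where }\lambda=(L+1)\epsilon+\tau.\tag{8}$$

### 6.3 A lower bound for the torsion

Take $L=(2n+2)p$ and write $\beta=\beta(\phi)$.

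**Lemma 8.** *If $\beta>m\epsilon$, then $\operatorname{Tors}H(\mathcal C)$ has a subquotient isomorphic to $(\Lambda_0/T^{p(\beta-m\epsilon)})^p$.*

*Proof.* Let $B=\langle a,b\rangle$, with $\partial b=T^\beta a$, be a direct summand of $C_1$. Let $B^\vee=\langle a^*,b^*\rangle\subset C_{-1}$ be the dual summand, so that $\partial a^*=\pm T^\beta b^*$. Insert $[M]\otimes a^{\otimes p}$ into $\Pi$, and restrict the values of $\Theta$ to $(B^\vee)^{\otimes p}$. This gives equivariant maps
$$W\longrightarrow\tilde{\mathcal C}\longrightarrow B^{\otimes p}.\tag{9}$$
The first map extends to $W\otimes B^{\otimes p}$, and $B$ is acyclic over $\Lambda$. So it sends $H_*(X/G;\Lambda_0)$ into $\operatorname{Tors}H(\mathcal C)$.

*Step 1: the composite in (9).* Choose a deformation retraction of $C_0$ onto its homology, defined over $\mathbb F_p$. Composing with it replaces $\mu(a\otimes\cdot)$ by a homotopic map $\nu:B^\vee\to H_*(M;\Lambda_0)$. The target is torsion free with zero differential, so $\nu(b^*)=0$.

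Since $\partial(a\otimes a^*)$ is divisible by $T^\beta$, Lemma 3(2) shows that $\nu(a^*)$ is congruent modulo $T^\beta$ to the projection of $T^{m\epsilon}\pi(a\otimes a^*)$. As $\beta>m\epsilon$, we get $\nu(a^*)=\pm T^{m\epsilon}\alpha$, where $\alpha$ satisfies the hypothesis of Lemma 6.

By (6), Lemma 5 and (F3), the composite (9) is equivariantly homotopic to
$$\sigma\mapsto\pm T^{mp\epsilon}\,\Psi(\sigma\otimes[M]\otimes\alpha^{\otimes p})\,a^{\otimes p}.$$

*Step 2: equivariant homology.* Let $P$ be a free resolution of the trivial $G$-module, and apply $P\otimes_G-$ to (9). For $W$ and $\tilde{\mathcal C}$ this computes the homology of the coinvariants, because $G$ permutes the simplices freely. Up to the factor $\pm T^{mp\epsilon}$, the composite becomes
$$H_*(X/G;\Lambda_0)\xrightarrow{\ \cap\,\psi([M],\alpha)\ }H_*(BG;\Lambda_0)\xrightarrow{\ \otimes a^{\otimes p}\ }H_*(P\otimes_GB^{\otimes p}).$$
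Here the last group is graded by giving $a$ degree 0 and $b$ degree 1.

Restrict the source to the degrees in $[N+p,N+2p)$, all of which are less than $L$. Project the targets to the degrees in $[p,2p)$. By Lemma 6, the first arrow is then a $p\times p$ matrix that is triangular with nonzero diagonal modulo $\Lambda_+$. So it is invertible over $\Lambda_0$.

*Step 3: the order of the classes.* Let $\eta_j$ generate $H_j(BG;\mathbb F_p)$. We claim that for $j\ge p$ the class $\eta_j\otimes a^{\otimes p}$ has annihilator $T^{p\beta}\Lambda_0$.

Filter $B^{\otimes p}$ by the number $i$ of factors $b$. The pieces with $0<i<p$ are free $G$-modules, so they have no group homology in positive degrees. Hence the only differential that can hit our class is the $p$-th one, from $\eta_{j-p+1}\otimes b^{\otimes p}$. Each of its $p$ steps contributes a factor $T^\beta$, and its remaining coefficient lies in $\mathbb F_p$. This coefficient is nonzero, because $B$ is acyclic over $\Lambda$. This proves the claim.

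Thus a submodule of $\operatorname{Tors}H(\mathcal C)$ surjects onto $(T^{mp\epsilon}\Lambda_0/T^{p\beta}\Lambda_0)^p$. ∎

*Proof of Theorem B.* Either $\beta\le m\epsilon$, or Lemma 8 and (8) give
$$p\big(p(\beta-m\epsilon)-(L+1)\epsilon-\tau\big)\le L\tau .$$
Divide by $p^2$ and let $p\to\infty$. In both cases
$$\beta\le(m+2n+2)\epsilon=(4n+5)\epsilon .$$
Now let $\epsilon\downarrow\gamma(\phi^k)$.

If $\phi$ is γ-rigid, so is each $\phi^j$, because $\gamma(\phi^{jk})\le j\gamma(\phi^k)$. Hence $\beta(\phi^j)=0$ for all $j\ge1$. ∎

*Proof of Corollary 2.* By Theorem B, the Floer complex of each iterate has no summand of type (1). So each iterate has exactly $\dim H_*(M;\mathbb Q)$ contractible fixed points, and these must be the contractible fixed points of $\phi$. Conversely, a map of $\mathbb{CP}^n$ with exactly $n+1$ periodic points is γ-rigid by [GG1, Theorem 5.1]. ∎

## 7. Proof of Theorem C

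Suppose that, for some compatible $J_0$, no nonconstant $J_0$-sphere passes through a point $x_0$. The quantum product and the classes $\psi$ are deformation invariant. We can therefore compute the contribution of each homology class with $J$ close to $J_0$ and with the point constraints at $x_0$. By Gromov compactness, nonzero classes contribute nothing to a count with a point constraint.

Let $\chi(\zeta)$ denote the coefficient of $[M]$ in $\zeta\in QH$. Cycles of positive codimension can be chosen to avoid $x_0$. Using the computation in Lemma 6, we obtain
$$pt*\zeta=\chi(\zeta)\,pt,\qquad \psi(\zeta,pt)=\pm\chi(\zeta)\,z^{N/2}.\tag{10}$$
In particular $\chi:QH\to\Lambda$ is a ring homomorphism.

**Step 1: a spectral norm built from the point class.** Put
$$\hat\gamma(H)=-c(pt;H)-c(pt;\bar H).$$
Duality between $C_1$ and $C_{-1}$ gives
$$-c(pt;\bar H)=\inf\{c(\zeta;H):\chi(\zeta)=1\}.$$
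Since $\chi$ is multiplicative, the triangle inequality shows that $\hat\gamma$ is a conjugation-invariant pseudonorm on $\widetilde{\mathrm{Ham}}$. Its zero set $Z$ is a normal subgroup. It is a proper subgroup, because $\hat\gamma(F)=\max F-\min F$ for a sufficiently small Morse function $F$.

By [Ba], $\mathrm{Ham}$ is simple and its central extension $\widetilde{\mathrm{Ham}}$ is perfect. If $Z$ had nontrivial image in $\mathrm{Ham}$, it would surject onto it. The quotient $\widetilde{\mathrm{Ham}}/Z$ would then be abelian, hence trivial. Therefore
$$\hat\gamma(H)>0\quad\text{whenever }\phi_H\ne\mathrm{id}.\tag{11}$$

**Step 2: an upper bound for $\hat\gamma$.** Take $H$ regular and $L=N$. By (4), there is an $N$-cycle $\xi=\sum\xi_\sigma\sigma$ of $X/G$ over $\mathbb F_p$ with $\langle z^{N/2},\xi\rangle=1$. The element
$$\sum\xi_\sigma\,\sigma\otimes T^{\epsilon(N-\operatorname{rk}q_0)}\,[T^{c(H)}e]$$
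is a cycle in $E^1_N$, defined over $\Lambda_0$.

By Lemma 7, the image of each later differential is killed by $T^{\beta+\epsilon}$, where $\beta=\beta(\phi)$. After multiplication by $T^{N(\beta+\epsilon)}$, our element is therefore the leading term of a cycle $Y\in\mathcal C$. By (7), in $H(\mathcal C\otimes\Lambda)$ we have
$$[Y]=\Pi^e\Big(\xi\otimes T^{c(H)+N(\beta+2\epsilon)-mp\epsilon}S^h+\text{terms in }H_{<N}(X/G)\otimes QH\Big).$$

Evaluate $\Theta(Y)$ on $y^{\otimes p}$. We use (6), Lemma 5, equation (10), and the identity $[\mu(e\otimes y)]=T^{m\epsilon+c(pt;\bar H)}pt$. The terms of degree less than $N$ contribute zero, and we get
$$\Theta(Y)(y^{\otimes p})=\pm T^{\,p\,c(pt;\bar H)+c(H)+N(\beta+2\epsilon)}\,\chi(S)^h .$$

The left side lies in $\Lambda_0$. Let $s$ be the leading exponent of $\chi(S)$, which is unchanged by reduction modulo large $p$. Taking leading exponents, dividing by $p$ and letting $p\to\infty$ gives
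$$-c(pt;\bar H)\le2n(\beta+2\epsilon)+\frac sk .$$

Apply this to $\bar H$, exchanging $u$ and $v$. This replaces $s$ by $\epsilon-s$ and leaves $\beta$ unchanged. Adding the two inequalities and letting $\epsilon\downarrow\gamma(\phi^k)$ yields
$$\hat\gamma(H)\le4n\,\beta(\phi)+(8n+1)\,\gamma(\phi^k).$$
By continuity this holds for every $H$.

If $\phi$ is γ-rigid, Theorem B now gives $\hat\gamma(H)=0$. By (11), $\phi=\mathrm{id}$. ∎

## References

[AS] H. Alizadeh, E. Shelukhin, *Invariant sets and spectral rigidity of Hamiltonian diffeomorphisms*, arXiv:2610.12279.

[AtS] M. Atallah, E. Shelukhin, *Hamiltonian no-torsion*, arXiv:2008.11758.

[BSWX] S. Bai, E. Shelukhin, N. Wilkins, G. Xu, *Quantum Steenrod powers and Hamiltonian maps*, arXiv:2607.25960.

[Ba] A. Banyaga, *Sur la structure du groupe des difféomorphismes qui préservent une forme symplectique*, Comment. Math. Helv. 53 (1978).

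[Bj] A. Björner, *Shellable and Cohen–Macaulay partially ordered sets*, Trans. AMS 260 (1980).

[BW] A. Björner, V. Welker, *Segre and Rees products of posets, with ring-theoretic applications*, J. Pure Appl. Algebra 198 (2005).

[BHS] L. Buhovsky, V. Humilière, S. Seyfaddini, *The action spectrum and $C^0$ symplectic topology*, Math. Ann. 380 (2021).

[CGG] E. Çineli, V. Ginzburg, B. Gürel, *On the generic behavior of the spectral norm*, arXiv:2310.00470.

[CS] E. Çineli, S. Seyfaddini, *The strong closing lemma and Hamiltonian pseudo-rotations*, arXiv:2210.00771.

[GG1] V. Ginzburg, B. Gürel, *Hamiltonian pseudo-rotations of projective spaces*, Invent. Math. 214 (2018).

[GG2] V. Ginzburg, B. Gürel, *Approximate identities and Lagrangian Poincaré recurrence*, arXiv:1812.00299.

[HS] H. Hofer, D. Salamon, *Floer homology and Novikov rings*, The Floer Memorial Volume, 1995.

[KS] A. Kislev, E. Shelukhin, *Bounds on spectral norms and barcodes*, arXiv:1810.09865.

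[Ma] J. P. May, *A general algebraic approach to Steenrod operations*, Lecture Notes in Math. 168, 1970.

[MS] D. McDuff, D. Salamon, *J-holomorphic curves and symplectic topology*, 2nd ed., AMS, 2012.

[PSS] S. Piunikhin, D. Salamon, M. Schwarz, *Symplectic Floer–Donaldson theory and quantum cohomology*, Contact and Symplectic Geometry, Cambridge, 1996.

[Po] L. Polterovich, *Growth of maps, distortion in groups and symplectic geometry*, Invent. Math. 150 (2002).

[Sc] M. Schwarz, *On the action spectrum for closed symplectically aspherical manifolds*, Pacific J. Math. 193 (2000).

[Se1] P. Seidel, *$\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings*, GAFA 7 (1997).

[Se2] P. Seidel, *Fukaya categories and Picard–Lefschetz theory*, EMS, 2008.

[Se3] P. Seidel, *The equivariant pair-of-pants product in fixed point Floer cohomology*, GAFA 25 (2015).

[SW] P. Seidel, N. Wilkins, *Covariant constancy of quantum Steenrod operations*, J. Fixed Point Theory Appl. 24 (2022).

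[Sh1] E. Shelukhin, *On the Hofer–Zehnder conjecture*, Ann. of Math. 195 (2022).

[Sh2] E. Shelukhin, *A symplectic Hilbert–Smith conjecture*, arXiv:2403.07195.

[SZ] E. Shelukhin, J. Zhao, *The $\mathbb Z/(p)$-equivariant product-isomorphism in fixed point Floer cohomology*, J. Symplectic Geom. 19 (2021).

[Us] M. Usher, *Hofer's metrics and boundary depth*, Ann. Sci. ÉNS 46 (2013).

[UZ] M. Usher, J. Zhang, *Persistent homology and Floer–Novikov theory*, Geom. Topol. 20 (2016).
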